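\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Existence of Resonances on Every Sheet\\ in Even-Dimensional Scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study resonances of compactly supported perturbations of the Laplacian in even dimensions, where the resolvent continues to a surface with infinitely many sheets. We prove that every nonzero real bounded potential and every non-flat smooth metric has infinitely many resonances on each non-physical sheet, with polynomial lower bounds on their number. Every nonconstant bounded measurable sound speed has at least one resonance on each such sheet. The proofs rest on the sign of the logarithmic term in the low-frequency expansion of the resolvent, which also yields an exact sum rule for the resonances of one sheet.
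\end{abstract}

\section{Introduction}

This paper concerns the existence of scattering resonances in even dimensions. Fix an even integer $d\ge2$ and consider the self-adjoint operator
\begin{equation}\label{eq:P}
P=\rho(x)^{-1}\big(-\nabla\cdot(\sigma(x)\nabla)+q(x)\big)\quad\text{on }L^2(\R^d,\rho\dd x),
\end{equation}
where $\sigma=I$, $\rho=1$ and $q=0$ outside a compact set. The cut-off resolvent of $P$ at $k^2$, first defined for $\Im k>0$, continues meromorphically to the logarithmic cover $\Lambda$ of $\mathbb C\setminus\{0\}$. Its poles are the resonances. The surface $\Lambda$ is divided into the sheets
\[
\Lambda_m=\{k\in\Lambda:\ m\pi<\arg k<(m+1)\pi\},\qquad m\in\mathbb Z,
\]
of which $\Lambda_0$ is the physical one. We write $\mathcal R_m$ for the resonances in $\Lambda_m$, repeated according to multiplicity, and $n_m(r)$ for the number of $\lambda\in\mathcal R_m$ with $1\le|\lambda|\le r$.

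Resonances encode the frequencies and decay rates of waves that leak to infinity; see \cite{DZ,Zw}. Vodev \cite{V1,V2} proved the upper bound $n_m(r)=O(r^d)$. Lower bounds are much harder, and even existence is delicate: there are complex-valued potentials with no resonances \cite{C06}. The basic question is whether a nontrivial self-adjoint perturbation must produce resonances on a given sheet. To the best of our knowledge, this has remained open for real potentials that change sign. For metrics in general even dimension, it has not been known whether there is a resonance on any sheet at all.

We answer both questions affirmatively, for all $m\ne0$; see Theorems \ref{thm:rough}--\ref{thm:metric}. Theorem \ref{thm:sum} relies on low-frequency expansion, an idea that Hong, Jin and Kian \cite{HJK} used for a different purpose, the recovery of a variable fractional order. They expand the Laplace transform of their data at the origin and find that the coefficient of each leading non-analytic power is a squared norm. Such a term cannot cancel, so one can argue from the powers that occur without knowing the medium. In even dimensions, the non-analytic part of the free resolvent at $k=0$ is $k^{d-2}\log k$ times an operator of fixed sign, see \eqref{eq:R0}. Each half-turn around the origin adds this operator once more. As a result, a determinant $f_m$, whose zeros are the resonances on $\Lambda_m$, has modulus at least one on both edges of the sheet (Lemma \ref{lem:det}). When $q=0$, the low-frequency expansion of $\log f_m$ contains no term $k^{d+1}$. Carleman's formula expresses the missing coefficient as a positive integral minus a sum over $\mathcal R_m$, so this sum cannot be empty (Theorem \ref{thm:sum}). The same sign, set against the behavior of $f_m$ at high frequency, gives the counting bounds (Lemma \ref{lem:count}).

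The closest earlier results are as follows. S\'a Barreto \cite{SB99} proved that nonzero smooth real potentials have infinitely many resonances on $\Lambda$ when $d\ge4$. Christiansen \cite{C19} obtained this for bounded real potentials, with a weaker statement if $d=4$. Both works count resonances on all sheets together and do not place one on a prescribed sheet. On a fixed sheet, the maximal order of growth $d$ is known for generic potentials \cite{CH10}, for potentials of one sign \cite{C15}, and for obstacles \cite{C17a}. For metrics, Tang treated the dimensions four and six (see the accounts in \cite{C17a,C17b}), and a sharp bound next to the physical sheet is known for perturbations that change the volume \cite{C17b}. Our results need no assumption of genericity, sign or volume. The determinant $f_m$ comes from the work of Christiansen and Hislop \cite{CH10,CH16,C17a}, and the half-plane form of Jensen's formula used below appears in \cite{Fr}. Sum rules that tie an integrated cross-section to a low-frequency coefficient are classical in wave physics; see \cite{No} and its references. The new step is to use the modulus of $f_m$ on the two edges as a source of zeros.

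Section \ref{sec:main} contains the statements. Section \ref{sec:prelim} introduces the determinant and bounds it. The expansion and the sum rule are proved in Section \ref{sec:sum}, and the existence theorems in Section \ref{sec:exist}. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $B$ for the open unit ball. The positive constants $c$ and $C$ may depend on $P$ and $m$. We identify $\{0\le\arg k\le\pi\}\subset\Lambda$ with the punctured closed upper half-plane, so that $-t$ means $e^{i\pi}t$ for $t>0$.

\section{Main results and discussions}\label{sec:main}

The following hypothesis is in force throughout.

\begin{assumption}\label{ass}
The dimension $d\ge2$ is even. The matrix $\sigma$ is real, symmetric, Lipschitz and uniformly positive definite. The functions $\rho,q\in L^\infty(\R^d)$ are real, and $\rho$ has a positive lower bound. The supports of $\sigma-I$, $\rho-1$ and $q$ are compact subsets of $B$.
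\end{assumption}

The radius of $B$ is only a normalization. The Lipschitz condition serves to exclude embedded eigenvalues. No non-trapping condition is imposed.

Let $S(k)=I-N(k)$ be the scattering matrix of $P$ on $L^2(\Sph)$, as defined in \eqref{eq:N}, and set
\begin{equation}\label{eq:fm}
f_m(k)=\det\big(I-mN(k)\big),\qquad m\in\mathbb Z.
\end{equation}
We begin with the low-frequency expansion of $f_m$ and the identity that it implies.

\begin{thm}\label{thm:sum}
Let $q=0$ and $m\ne0$. There is a real constant $c_0$ such that
\begin{equation}\label{eq:low}
\log f_m(k)=imc_0k^d+O\big(|k|^{d+2}|\log k|^2\big)\quad\text{as }k\to0,\ |\arg k|\le2\pi.
\end{equation}
Moreover, with absolute convergence on both sides,
\begin{equation}\label{eq:sum}
(-1)^m\sum_{\lambda\in\mathcal R_m}\frac{\sin((d+1)\arg\lambda)}{|\lambda|^{d+1}}
=\frac{d+1}{4\pi}\int_0^\infty\sum_{\pm}\log\det\big(I+m(m\pm1)N(t)^*N(t)\big)\frac{\dd t}{t^{d+2}}.
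\end{equation}
\end{thm}

The integers $m(m\pm1)$ are nonnegative and not both zero. Hence the right-hand side of \eqref{eq:sum} is positive as soon as the medium scatters, and we obtain an existence theorem for rough media.

\begin{thm}[Rough media]\label{thm:rough}
Let $q=0$. Unless $S(t)=I$ for all $t>0$, every sheet $\Lambda_m$ with $m\neq0$ contains a resonance. In particular, this conclusion holds for $P=-\rho^{-1}\Delta$ whenever $\rho\not\equiv1$.
\end{thm}

For potentials and smooth metrics, each sheet carries infinitely many resonances.

\begin{thm}[Potentials]\label{thm:pot}
Let $P=-\Delta+q$ with $q\not\equiv0$, and let $m\ne0$. Then
\[
\sum_{\lambda\in\mathcal R_m,\ |\lambda|\ge1}|\lambda|^{-\max\{1,\,d-3\}}=\infty.
\]
If $d\ge4$, then also $\limsup_{r\to\infty}n_m(r)/r^{d-3}>0$.
\end{thm}

\begin{thm}[Metrics]\label{thm:metric}
Let $g$ be a smooth Riemannian metric on $\R^d$ that is Euclidean outside a compact set and is not flat. Let $P=-\Delta_g$ and $m\ne0$. Then
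\[
\sum_{\lambda\in\mathcal R_m,\ |\lambda|\ge1}|\lambda|^{1-d}=\infty
\qquad\text{and}\qquad
\limsup_{r\to\infty}\frac{n_m(r)}{r^{d-1}}>0.
\]
\end{thm}

\begin{remark}
Neither hypothesis can be dropped. Theorem \ref{thm:pot} fails for complex potentials \cite{C06}, and a flat metric that is Euclidean outside a compact set is isometric to the Euclidean one. The exponents fall short of the value $d$ in Vodev's upper bound, and we do not claim that they are optimal.
\end{remark}

\section{Preliminaries: Continuation, determinant and growth}\label{sec:prelim}

\subsection{Continuation of the resolvent}

Let $X=H^1(B)$. We regard its dual $X^*$ as the space of distributions in $H^{-1}(\R^d)$ supported in $\overline B$, with the bilinear pairing $\langle\cdot,\cdot\rangle$. Define $E(k):L^2(\Sph)\to X$ and $E^\sharp(k):X^*\to L^2(\Sph)$ by
\[
(E(k)\psi)(x)=\int_{\Sph}e^{ik\omega\cdot x}\psi(\omega)\dd\omega,\qquad
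(E^\sharp(k)v)(\omega)=\langle v,e^{-ik\omega\cdot x}\rangle .
\]
These are entire families of Hilbert--Schmidt operators. The product $J(k)=E(k)E^\sharp(k)$ is even in $k$ and nonnegative for real $k$. The series for the Hankel function shows that $R_0(k)=(-\Delta-k^2)^{-1}:X^*\to X$ has the form
\begin{equation}\label{eq:R0}
R_0(k)=\Phi(k^2)-\frac{\gamma}{\pi}\,k^{d-2}(\log k)\,J(k),\qquad \gamma=\tfrac12(2\pi)^{1-d}.
\end{equation}
Here $\Phi$ is entire, and $\Phi(0)$ is convolution with the Newtonian kernel, or with the logarithmic kernel plus a constant if $d=2$.

Put $W_0=-\nabla\cdot((\sigma-I)\nabla)$ and $W(k)=W_0+q-k^2(\rho-1)$, both acting from $X$ to $X^*$, and let
\[
L(k)=I+R_0(k)W(k),\qquad k\in\Lambda.
\]
This operator differs by a compact one from $I+R_0(i)W_0$, which has the inverse $I-(1-\nabla\cdot\sigma\nabla)^{-1}W_0$. Thus $L$ is a holomorphic Fredholm family of index zero on $X$. The resolvent $R(k)=(-\nabla\cdot\sigma\nabla+q-k^2\rho)^{-1}:X^*\to X$ satisfies
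\[
R=L^{-1}R_0,\qquad L^{-1}=I-RW.
\]
The resonances are therefore the points where $L$ is not invertible. We count them with their multiplicity as characteristic values of $L$ in the sense of Gohberg and Sigal \cite[Appendix C]{DZ}.

By Rellich's lemma and unique continuation, $L(\pm t)$ is invertible for $t>0$. For $\Im k>0$, it is invertible unless $k^2$ is a negative eigenvalue of $P$. Hence $L(k)$ is invertible for $\Im k\ge0$ and $|k|>a_0$, where $a_0$ is large in general and $a_0=0$ if $q=0$. Wherever $L(k)$ is invertible, set
\begin{equation}\label{eq:N}
T(k)=W(k)L(k)^{-1},\qquad N(k)=i\gamma k^{d-2}E^\sharp(k)T(k)E(k),\qquad S(k)=I-N(k).
\end{equation}
For $t>0$, this is the stationary formula for the scattering matrix, and $S(t)$ is unitary \cite{Ya}. Consequently
\begin{equation}\label{eq:unit}
N(t)+N(t)^*=N(t)^*N(t),\qquad \|N(t)\|\le2.
\end{equation}

\subsection{The determinant on the edges of a sheet}

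Fix $m\neq0$ and write $u=\log|f_m|$ and $U(t)=u(t)+u(-t)$.

\begin{lemma}\label{lem:det}
For $\Im k>0$ and $|k|>a_0$, the point $e^{im\pi}k$ is a resonance if and only if $f_m(k)=0$, and the multiplicities agree. For $t>a_0$,
\begin{equation}\label{eq:edge}
f_m(-t)=\frac{f_{m+1}(t)}{f_1(t)},\qquad
u(\pm t)=\tfrac12\log\det\big(I+m(m\mp1)N(t)^*N(t)\big).
\end{equation}
In particular, $f_m(\pm t)\neq0$ and
\begin{equation}\label{eq:comp}
u(\pm t)\ge0,\qquad c\|N(t)\|_2^2\le U(t)\le C\|N(t)\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
The operators $W$ and $J$ are even in $k$, and $d$ is even. So \eqref{eq:R0} gives
\[
L(e^{im\pi}k)L(k)^{-1}=I-im\gamma k^{d-2}E(k)E^\sharp(k)T(k).
\]
The determinant of the right-hand side is $f_m(k)$. This proves the first assertion and, by multiplicativity, the first identity in \eqref{eq:edge}. By \eqref{eq:unit},
\[
(I-jN(t))^*(I-jN(t))=I+j(j-1)N(t)^*N(t),\qquad j\in\mathbb Z.
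\]
Taking $j=m$, $m+1$ and $1$ gives the second identity. The bounds \eqref{eq:comp} follow from $\|N(t)\|\le2$.
\end{proof}

\subsection{Growth estimates}

\begin{lemma}\label{lem:growth}
For $|k|$ and $r$ large and $\Im k>0$,
\begin{gather}
u(k)\le C\Big(|k|+\log^+\frac1{\Im k}\Big)^d,\label{eq:growth}\\
\int_r^{2r}\|N(t)\|_1\dd t\le Cr^d.\label{eq:mean}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Pi_\ell$ project onto the spherical harmonics of degree $\ell$, and let $\Pi_{\ge\ell}=\sum_{j\ge\ell}\Pi_j$. The rank of $\Pi_\ell$ is at most $C(1+\ell)^{d-2}$. The terms of degree less than $\ell$ in the Taylor series of $e^{\pm ik\omega\cdot x}$ are annihilated by $\Pi_{\ge\ell}$. Therefore
\[
\|E(k)\Pi_{\ge\ell}\|+\|\Pi_{\ge\ell}E^\sharp(k)\|\le Ce^{C|k|-\ell}.
\]
Since $T=W-WRW$, the spectral theorem bounds $\|T(k)\|$ by $C|k|^C/y$, where $y=\min\{1,\Im k\}$. Hence
\begin{equation}\label{eq:tail}
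\|N(k)\Pi_{\ge\ell}\|\le Cy^{-1}e^{C|k|-\ell},\qquad
|\tr\Pi_\ell N(k)\Pi_\ell|\le Cy^{-1}e^{C|k|-\ell}.
\end{equation}
The first bound shows that the singular values satisfy $s_j(N(k))\le Cy^{-1}\exp(C|k|-cj^{1/(d-1)})$. Now \eqref{eq:growth} follows from Weyl's inequality $|f_m|\le\prod_j(1+|m|s_j(N))$.

To prove \eqref{eq:mean}, take $0\le\chi\in C_c^\infty(\frac12,4)$ with $\chi=1$ on $[1,2]$, and $\psi\in C_c^\infty(-1,1)$ with $\psi=1$ near $0$. The function
\[
\widetilde\chi(t+iy)=\big(\chi(t/r)+iyr^{-1}\chi'(t/r)\big)\psi(y)
\]
satisfies $|\bar\partial\widetilde\chi|\le Cy$ for $y>0$. By \eqref{eq:unit}, Stokes' formula and the second bound in \eqref{eq:tail},
\[
\int_r^{2r}\|N(t)\Pi_\ell\|_2^2\dd t\le2\Re\int\chi(t/r)\tr\big(\Pi_\ell N(t)\Pi_\ell\big)\dd t\le Ce^{C_1r-\ell}
\]
for some $C_1>0$. By the Cauchy--Schwarz inequality, the degrees $\ell\ge2C_1r$ contribute $O(1)$ to $\sum_\ell\int_r^{2r}\|N\Pi_\ell\|_1\dd t$. The remaining degrees span a space of dimension $O(r^{d-1})$. Since $\|N\|\le2$, they contribute $O(r^d)$.
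\end{proof}

\section{Proof of Theorem \ref{thm:sum}}\label{sec:sum}

In this section $q=0$. We first expand $f_m$ at the origin, and then insert the expansion into a formula of Carleman type.

\subsection{The expansion at the origin}

We have $W_01=0$ and $\langle W_0v,1\rangle=0$ for all $v\in X$. In particular, $J(0)W_0=0$. So even for $d=2$, formula \eqref{eq:R0} gives
\[
L(k)=L_0+k^2\Psi_1(k^2)+k^2(\log k)\Psi_2(k^2),\qquad L_0=I+\Phi(0)W_0,
\]
with entire $\Psi_1$ and $\Psi_2$.

The operator $L_0$ is invertible. Indeed, it is Fredholm of index zero, because $\Phi(0)-R_0(i)$ is compact. If $L_0v=0$, then $-\Phi(0)W_0v$ extends $v$ to a solution of $\nabla\cdot\sigma\nabla v=0$ in $\R^d$. This solution tends to zero at infinity, since $W_0v$ has compact support and mean zero. The maximum principle gives $v=0$.

A Neumann series now yields, for $|\arg k|\le2\pi$ and $k\to0$,
\[
T(k)=T_0+k^2T_1+k^2(\log k)T_2+O\big(|k|^4|\log k|^2\big),\qquad T_0=W_0L_0^{-1}.
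\]
Since $L_01=1$, we have $T_0E(0)=0$ and $E^\sharp(0)T_0=0$. It follows that
\[
E^\sharp(k)T_0E(k)=\big(E^\sharp(k)-E^\sharp(0)\big)T_0\big(E(k)-E(0)\big)=O(|k|^2)
\]
in the trace norm, and hence
\begin{equation}\label{eq:Nsmall}
\|N(k)\|_1=O\big(|k|^d|\log k|\big).
\end{equation}
Furthermore, $\tr N=i\gamma k^{d-2}\tr(TJ)$, where $J$ is entire in $k^2$ and $T_0J(0)=0$. Thus there are constants $a_1$ and $a_2$ such that
\[
\tr N(k)=k^d(a_1+a_2\log k)+O\big(|k|^{d+2}|\log k|^2\big).
\]
By \eqref{eq:Nsmall} and $2d\ge d+2$, the function $\log f_m$ equals $-m\tr N$ up to an error of the same order. By \eqref{eq:comp} and \eqref{eq:Nsmall},
\begin{equation}\label{eq:usmall}
u(\pm t)=O\big(t^{2d}|\log t|^2\big)\quad\text{as }t\to0.
\end{equation}
Comparing the two expressions at $k=t$ gives $\Re a_1=\Re a_2=0$. Comparing them at $k=-t$ then gives $\Re(i\pi a_2)=0$. Hence $a_2=0$ and $a_1$ is purely imaginary, which is \eqref{eq:low}.

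\subsection{The sum rule}

Let $k_j=r_je^{i\theta_j}$ be the zeros of $f_m$ in the upper half-plane. By \eqref{eq:low}, there are none with $|k|\le a$ if $a>0$ is small. For odd $p\ge1$ and $R>a$, the harmonic function
\[
\phi(re^{i\theta})=(r^{-p}-r^pR^{-2p})\sin p\theta
\]
vanishes on the real axis and on $|k|=R$. Green's formula on the upper half of the annulus $a<|k|<R$ gives
\begin{equation}\label{eq:carl}
\begin{aligned}
2\pi\sum_{r_j<R}\phi(k_j)={}&p\int_a^R\Big(1-\frac{t^{2p}}{R^{2p}}\Big)\frac{U(t)}{t^{p+1}}\dd t+\frac{2p}{R^p}\int_0^\pi u(Re^{i\theta})\sin p\theta\dd\theta\\
&+a\int_0^\pi\big(u\,\partial_r\phi-\phi\,\partial_ru\big)\big|_{r=a}\dd\theta .
\end{aligned}
\end{equation}
The two half-axes enter with the same sign because $p$ is odd.

From \eqref{eq:comp} and Lemma \ref{lem:growth} we have
\[
\int_r^{2r}U(t)\dd t\le Cr^d,\qquad \int_0^\pi u^+(Re^{i\theta})\dd\theta\le CR^d.
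\]
For $p=1$, all terms on the left of \eqref{eq:carl} are nonnegative. Using \eqref{eq:carl} with the radii $R$ and $2R$, we obtain
\begin{equation}\label{eq:apriori}
\sum_{r_j<R}\frac{\sin\theta_j}{r_j}\le CR^{d-1},\qquad \int_0^\pi|u(Re^{i\theta})|\sin\theta\dd\theta\le CR^d.
\end{equation}

Now take $p=d+1$, and note that $|\sin p\theta|\le p\sin\theta$. By \eqref{eq:apriori}, the series $\sum_jr_j^{-p}\sin p\theta_j$ converges absolutely, and all terms of \eqref{eq:carl} that carry a negative power of $R$ tend to zero as $R\to\infty$. We pass to this limit and then let $a\to0$. The integral of $U(t)t^{-p-1}$ converges at $0$ by \eqref{eq:usmall}.

It remains to consider the last term of \eqref{eq:carl}. By \eqref{eq:low},
\[
u(re^{i\theta})=-mc_0r^d\sin d\theta+O\big(r^{d+2}|\log r|^2\big),
\]
and Cauchy's estimates allow us to differentiate this expansion. Its leading term is orthogonal to $\sin(d+1)\theta$ on $(0,\pi)$. The remainder contributes $O(a|\log a|^2)$, which tends to zero. We conclude that
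\[
\sum_j\frac{\sin(d+1)\theta_j}{r_j^{d+1}}=\frac{d+1}{2\pi}\int_0^\infty\frac{U(t)}{t^{d+2}}\dd t.
\]
In view of Lemma \ref{lem:det}, this is \eqref{eq:sum}. \qed

\section{Resonances on every sheet}\label{sec:exist}

\subsection{Proof of Theorem \ref{thm:rough}}

If $\mathcal R_m$ is empty for some $m\neq0$, then \eqref{eq:sum} forces $N(t)=0$ for all $t>0$. This proves the first assertion.

Suppose now that $\sigma=I$ and $N\equiv0$, and put $\rho_1=\rho-1$. We must show that $\rho_1=0$. Here $T(t)=-t^2\rho_1-t^4\rho_1R_0(t)\rho_1+O(t^6|\log t|^2)$. With $e_\omega=e^{it\omega\cdot x}$, the identity $\tr N(t)=0$ therefore reads
\[
|\Sph|\int\rho_1\dd x+t^2\int_{\Sph}\langle\rho_1e_{-\omega},R_0(t)\rho_1e_\omega\rangle\dd\omega=O\big(t^4|\log t|^2\big).
\]
Letting $t\to0$ gives $\int\rho_1\dd x=0$. The logarithmic term of \eqref{eq:R0} then contributes only $O(t^2|\log t|)$ to the second integral. Dividing by $t^2$ and letting $t\to0$ again, we get
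\[
0=\langle\rho_1,\Phi(0)\rho_1\rangle=\|\nabla\Phi(0)\rho_1\|_{L^2(\R^d)}^2 .
\]
Hence $\rho_1=0$. \qed

\subsection{A counting lemma}

Choose a large $a>\max\{1,a_0\}$ such that $f_m$ has no zero on the boundary of $D=\{\Im k>0,\ |k|>a\}$. Orient $\partial D$ from left to right, and fix a continuous branch $\log f_m=u+i\Theta$ along it. From now on, $k_j$ denote the zeros of $f_m$ in $D$.

\begin{lemma}\label{lem:count}
Let $s$ be an odd integer with $-1\le s\le d-1$. Suppose that there are $b_\pm\in\R$ such that, for all large $r$,
\begin{equation}\label{eq:hyp}
cr^{s+1}\le\int_r^{2r}U(t)\dd t\le Cr^{s+1},\qquad
\int_r^{2r}|\Theta(\pm t)-b_\pm t^{s+1}|\dd t\le Cr^{s+1}.
\end{equation}
Then every $w$ that is holomorphic near $\overline D$, with $|w|+|kw'|=O(|k|^{-d-1})$, satisfies
\begin{equation}\label{eq:trace}
\sum_jw(k_j)=\frac{i}{2\pi}\int_{\partial D}w'\log f_m\dd k.
\end{equation}
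Moreover, for all large $r$,
\begin{equation}\label{eq:log}
\sum_{|k_j|\le r}|k_j|^{-s}\ge c\log r.
\end{equation}
\end{lemma}

\begin{proof}
Let $n(r)$ be the number of $k_j$ with $|k_j|\le r$. Apply the argument principle to $D\cap\{|k|<r\}$, divide by $r$ and integrate. This gives
\[
2\pi\int_a^R\frac{n(r)}r\dd r=\int_a^R\frac{\Theta(r)-\Theta(-r)}{r}\dd r+\int_0^\pi\big(u(Re^{i\theta})-u(ae^{i\theta})\big)\dd\theta .
\]
With \eqref{eq:growth} and \eqref{eq:hyp}, we obtain
\begin{equation}\label{eq:jensen}
n(R)\le CR^d,\qquad\int_0^\pi|u(Re^{i\theta})|\dd\theta\le CR^d.
\end{equation}

Let $\phi(k)=w(k)\chi(|k|/R)$, where $\chi\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. Denote by $\partial_\nu$ and $\partial_\tau$ the outward normal and the tangential derivative on $\partial D$. The Cauchy--Riemann equations give $\partial_\nu u=\partial_\tau\Theta$ and $\partial_\nu w=-i\partial_\tau w$. By Green's formula and one integration by parts along $\partial D$,
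\[
2\pi\sum_j\phi(k_j)=\int_Du\,\Delta\phi\dd A-\int_{\partial D}\big(\Theta\,\partial_\tau\phi+u\,\partial_\nu\phi\big)|\mathrm dk|.
\]
The function $\Delta\phi$ is $O(R^{-d-3})$ and is supported where $|k|$ is comparable to $R$. By \eqref{eq:hyp} and \eqref{eq:jensen}, all terms containing derivatives of $\chi$ are $O(1/R)$. Letting $R\to\infty$ proves \eqref{eq:trace}.

To prove \eqref{eq:log}, we use \eqref{eq:trace} with
\[
w(k)=k^{-s}(1-ik/R)^{-p},\qquad p=2d+2,\quad R\ge a.
\]
The semicircle $|k|=a$ contributes $O(1)$, uniformly in $R$. Since $s+1$ is even,
\[
w'(\pm t)=\begin{cases}-s\,t^{-s-1}+O(t^{-s}/R),&0<t\le R,\\[2pt] O\big(t^{-s-1}(R/t)^p\big),&t\ge R.\end{cases}
\]
Summing \eqref{eq:hyp} over dyadic intervals, we find
\begin{gather*}
\sum_\pm\int_a^\infty u(\pm t)\Re w'(\pm t)\dd t=-s\int_a^R\frac{U(t)}{t^{s+1}}\dd t+O(1),\\
\int_a^\infty\big(\Theta(\pm t)-b_\pm t^{s+1}\big)\Im w'(\pm t)\dd t=O(1).
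\end{gather*}
The substitution $t\mapsto Rt$ shows that $\int_a^\infty t^{s+1}\Im w'(\pm t)\dd t$ is a constant multiple of $R$, up to an error $O(1)$. The imaginary part of \eqref{eq:trace} thus becomes
\[
2\pi\Im\sum_jw(k_j)=\beta R-s\int_a^R\frac{U(t)}{t^{s+1}}\dd t+O(1),
\]
with $\beta\in\R$ independent of $R$. For large $R$, the integral lies between $c\log R$ and $C\log R$. So, whether or not $\beta$ vanishes, $\sum_j|w(k_j)|\ge c\log R$.

Finally, $|w(k)|\le|k|^{-s}\min\{1,(R/|k|)^p\}$ in $D$. By \eqref{eq:jensen}, the zeros with $|k_j|>R^2$ contribute $O(R^{2d-2s-p})=O(1)$ to this sum. This proves \eqref{eq:log} with $r=R^2$.
\end{proof}

If $s\ge1$, then \eqref{eq:log} and summation by parts rule out $n(r)=o(r^s)$. By Lemma \ref{lem:det}, we then have $\limsup_{r\to\infty}n_m(r)/r^s>0$.

\subsection{Proof of Theorem \ref{thm:pot}}

Here $W=q$, and we may work in $L^2(B)$ in place of $X$ and $X^*$. For $t\ge1$ we have the standard bounds \cite{Ya}
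\begin{equation}\label{eq:std}
\|R_0(t)\|\le Ct^{-1},\qquad\|E(t)\|\le Ct^{(1-d)/2},\qquad\|E(t)\|_2\le C.
\end{equation}
Hence $T(t)=q+O(t^{-1})$ as $t\to\infty$, and
\[
\|N(t)\|\le Ct^{-1},\qquad\|N(t)\|_2^2\le Ct^{d-3},\qquad
\tr N(t)=i\gamma|\Sph|\,t^{d-2}\int q\dd x+O(t^{d-3}).
\]
Moreover, $N(t)$ differs by $O(t^{(d-5)/2})$ in the Hilbert--Schmidt norm from the operator with kernel $i\gamma t^{d-2}\widehat q(t(\omega'-\omega))$. The sphere $t(\Sph-\omega)$ converges locally to the hyperplane $\omega^\perp$, so Fatou's lemma gives
\[
\liminf_{t\to\infty}t^{d-1}\iint|\widehat q(t(\omega'-\omega))|^2\dd\omega'\dd\omega\ge\int_{\Sph}\int_{\omega^\perp}|\widehat q(\xi)|^2\dd\xi\dd\omega>0.
\]
By \eqref{eq:comp}, it follows that $ct^{d-3}\le U(t)\le Ct^{d-3}$ for large $t$.

For each fixed $j$ and large $t$, a continuous branch of $\log f_j(t)$ equals $-j\tr N(t)+O(\|N(t)\|_2^2)$. Together with \eqref{eq:edge}, this yields
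\[
\Theta(\pm t)=bt^{d-2}+c_\pm+O(t^{d-3})
\]
with real constants $b$ and $c_\pm$. Thus \eqref{eq:hyp} holds with $s=d-3$. For $d\ge4$, Lemma \ref{lem:count} completes the proof.

Let $d=2$. Then \eqref{eq:log} with $s=-1$ shows that there are infinitely many $k_j$. Suppose that $\sum_j|k_j|^{-1}<\infty$, and put
\[
G(R)=\sum_j(R-ik_j)^{-1},\qquad R>0.
\]
Both $G$ and $G'$ tend to zero at infinity. Since $\log f_m$ is bounded on $\partial D$, formula \eqref{eq:trace} with $w(k)=(R-ik)^{-3}$ gives $G''(R)=O(R^{-3})$. Hence $RG(R)$ is bounded as $R\to\infty$. But each term $R\Re(R-ik_j)^{-1}$ is positive and tends to $1$. By Fatou's lemma, there are only finitely many $k_j$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:metric}}

After a dilation, $-\Delta_g$ satisfies Assumption \ref{ass} with $\rho=\sqrt{\det g}$, $\sigma=\rho g^{-1}$ and $q=0$. We use two published results.
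\begin{itemize}
\item[(A)] The continuous scattering phase, defined by $\det S(t)=e^{i\eta(t)}$, satisfies $\eta(t)=\eta_0t^d+O(t^{d-1})$ for some $\eta_0\in\R$. No assumption on trapping is needed \cite{Ro,C98}.
\item[(B)] A smooth metric on a closed Euclidean ball whose distances between boundary points equal the Euclidean ones is flat \cite{Gr}.
\end{itemize}
The next lemma says that a non-flat metric scatters a fixed proportion of high-frequency waves.

\begin{lemma}\label{lem:deflect}
We have $\int_r^{2r}\|N(t)\|_2^2\dd t\ge cr^d$ for all large $r$.
\end{lemma}

\begin{proof}
Let $\varphi^\tau$ and $\varphi_0^\tau$ be the Hamiltonian flows of $|\xi|_g^2$ and $|\xi|^2$. Let $B'$ be the ball of radius $2$, and let $Z$ be the set of $(x,\xi)$ with $x\in\partial B'$, $|\xi|=3/2$ and $x\cdot\xi<0$. By Liouville's theorem, the geodesic issued from almost every $z\in Z$ leaves $B'$, and it never returns.

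Suppose that each of these geodesics satisfies $\varphi^\tau z=\varphi_0^\tau z$ for large $\tau$. Following the straight line backwards, we see that equality holds at the time when this line leaves $B'$. By continuity, the same is true for every $z\in Z$. Thus every geodesic entering $B'$ has the endpoints and the length of a straight chord. By (B), the metric is flat, contrary to the hypothesis.

Hence there are $z\in Z$ and $\tau>0$ such that $\varphi^\tau z\ne\varphi_0^\tau z$, while $\varphi^\tau z$ lies outside $B'$ and points outwards. Choose a compact neighborhood $K\subset\{1<|\xi|<2\}$ of $z$ with the following properties: the sets $\varphi^\tau(K)$ and $\varphi_0^\tau(K)$ are disjoint, and the backward rays from $K$ and the forward rays from $\varphi^\tau(K)$ miss $\overline B$.

Put $h=1/r$ and $Q=\psi(hD)\chi(x)$. Here $0\le\chi,\psi\le1$ are smooth, and $\chi(x)\psi(\xi)$ is supported in $K$ and equals $1$ near $z$. Let $H_0=-\Delta$ and $H=\rho^{1/2}P\rho^{-1/2}$ on $L^2(\R^d)$. Let $\Omega_\pm$ be the wave operators of this pair, and let $\mathbf S=\Omega_+^*\Omega_-$. The coefficients of $H-H_0$ are supported in $B$. Cook's integral formula and non-stationary phase therefore give
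\[
\Omega_-Q=Q+O(h^\infty),\qquad \Omega_+Q'=Q'+O(h^\infty)
\]
in operator norm, for any semiclassical cutoff $Q'$ supported sufficiently close to $\varphi^\tau(K)$. By Egorov's theorem \cite{Zb}, we can choose $Q'$ so that $e^{-ih\tau H}Q=Q'e^{-ih\tau H}Q+O(h^\infty)$. The intertwining property of $\Omega_+$ and a second use of Egorov's theorem now give
\[
\mathbf SQ=e^{ih\tau H_0}e^{-ih\tau H}Q+O(h^\infty),\qquad Q^*\mathbf SQ=O(h^\infty).
\]
By the semiclassical Weyl law, $Q^*Q$ has at least $ch^{-d}$ eigenvalues above $1/2$. So $Q^*(I-\mathbf S)Q$ has at least as many singular values above $1/4$, and $\|(I-\mathbf S)Q\|_2^2\ge cr^d$.

In the Fourier representation, $I-\mathbf S$ acts as $N(t)$ on the sphere of radius $t$. The restriction of $\widehat{\chi v}$ to this sphere, parametrized by $\Sph$, has $L^2$ norm at most $Ct^{(1-d)/2}\|v\|_{L^2}$, as in \eqref{eq:std}. Since $\psi$ is supported in $1<|\xi|<2$, integration in polar coordinates yields
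\[
\|(I-\mathbf S)Q\|_2^2\le C\int_r^{2r}\|N(t)\|_2^2\dd t .\qedhere
\]
\end{proof}

We verify \eqref{eq:hyp} with $s=d-1$. The lower bound on $U$ follows from \eqref{eq:comp} and Lemma \ref{lem:deflect}. The upper bound follows from \eqref{eq:comp}, \eqref{eq:mean} and $\|N\|_2^2\le2\|N\|_1$.

For the argument $\Theta$, we write, at a frequency $t>0$,
\[
I-jN=I+|j|N\quad(j\le0),\qquad I-jN=S\big(I+(j-1)N^*\big)\quad(j\ge1).
\]
The operators $N$ and $N^*$ are normal, with spectrum in $\{\Re\zeta\ge0\}$, where $|\log(1+\zeta)|\le|\zeta|$. Hence a continuous branch of $\log f_j(t)$ equals $O(1+\|N(t)\|_1)$ if $j\le0$, and $i\eta(t)+O(1+\|N(t)\|_1)$ if $j\ge1$. By \eqref{eq:edge} and (A), there are $b_\pm\in\R$ such that
\[
\Theta(\pm t)=b_\pm t^d+O\big(t^{d-1}+\|N(t)\|_1\big).
\]
The second condition in \eqref{eq:hyp} now follows from \eqref{eq:mean}. Lemma \ref{lem:count} completes the proof. \qed

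\section{Conclusion}

In even dimensions, no non-physical sheet is free of resonances for a nonzero real potential, a non-flat metric or a nonconstant sound speed. The mechanism is the fixed sign of the logarithmic term of the resolvent at zero frequency, which keeps the determinant $f_m$ outside the open unit disc on both edges of the sheet. Several questions are left open. We have not reached the order of growth $d$, which would seem to require lower bounds on $f_m$ away from the real axis. For merely measurable sound speeds we obtain one resonance on each sheet, and it is natural to expect infinitely many. In odd dimensions the logarithmic term is absent and the relevant determinant has modulus one on the real axis, so the present argument does not apply there.

\end{document}
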